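\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qand}{\quad \textrm{and} \quad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Bohr sets of logarithmic rank]{Bohr sets of logarithmic rank: the polynomial Bogolyubov theorem for products of simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the polynomial Bogolyubov conjecture for direct products of non-abelian simple groups, finite or compact. If $A$ has density $\alpha$, then $(AA^{-1})^8$ contains the product of all but at most $13\log(1/\alpha)$ of the factors. This gives Bohr sets of logarithmic rank, defined by representations whose dimensions have product $\alpha^{-O(1)}$. The latter bound is optimal up to the constant. The method also applies to symmetric groups: if $A \subset \Sym(n)$ has density $\alpha \geq e^{-cn}$, then an absolutely bounded power of $AA^{-1}$ contains the alternating group on $n-t$ points, where $t \leq n/2$ and $\binom{n}{t} \leq \alpha^{-O(1)}$.
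\end{abstract}

\maketitle

\section{Main results}

Let $\Gamma$ be a discrete group. For a finite-dimensional unitary representation $\sigma$ of $\Gamma$, put $|\gamma|_\sigma = \|\sigma(\gamma) - 1\|_{\mathrm{op}}$. A finite set $S$ of such representations, all irreducible, and a number $\eps > 0$ determine the \textbf{Bohr set}
\[
U_{S,\eps} = \big\{ \gamma \in \Gamma \, : \, |\gamma|_\sigma < \eps \ \textrm{ for every $\sigma \in S$} \big\}
\]
of \textbf{rank} $|S|$ and \textbf{radius} $\eps$. In a non-abelian group the rank can often be lowered by taking tensor products, so we shall also keep track of $\prod_{\sigma \in S} \dim \sigma$. For amenable $\Gamma$, we write $d^*$ for the upper Banach density along left F\o lner sequences. For a non-trivial compact group $H$, we write $m_H$ for its Haar probability measure and $d_H$ for the least dimension of a non-trivial irreducible representation. Logarithms are natural. \\

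Bogolyubov \cite{Bog} showed that if $B \subset \bZ$ has density $\beta > 0$, then $B - B + B - B$ contains a Bohr set whose rank and radius are controlled by $\beta$. Hegyv\'ari and Ruzsa \cite{HR} asked for such control over triple sums. Bj\"orklund and Griesmer \cite{BG} obtained it in every amenable group, and for measure-preserving actions of every discrete group, with rank polynomial in the inverse densities. Their theorem states no bound on the dimensions of the representations. Qualitative non-abelian theorems which do bound them are due to Conant \cite{Con} and to Conant, Hrushovski and Pillay \cite{CHP}.

The true rank is expected to be exponentially smaller. The \emph{polynomial Bogolyubov conjecture} asserts that some \emph{fixed} number of summands produces rank $O(\log(1/\beta))$; see \cite[Conjecture 1]{HKL} for its formulation in $\bF_2^n$. Sanders \cite{San} obtained rank $O(\log^4(2/\beta))$. Recent work of Fei \cite{Fei}, of Hosseini, Kelley and Lovett \cite{HKL}, and of Polcyn, Reiher and Schoen \cite{PRS} lowers the exponent to $3$ for four summands, and to $2$ for more summands in $\bF_2^n$. Gowers, Green, Manners and Tao \cite{GGMT} reach the exponent $1$ in $\bF_2^n$, but with an unbounded number of summands. It is shown in \cite{HKL} that almost periodicity, as formulated there, cannot reach the exponent $1$ with any fixed number of summands.

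Polynomial bounds are known inside certain simple groups. Evra, Kindler and Lifshitz \cite{EKL} treated special linear groups. Keevash and Lifshitz \cite{KL} treated subsets of alternating groups of density at least $\exp(-n^{1-\eps})$, using a number of factors that depends on $\eps$. Both works exploit large dimensions of representations. The closest non-abelian relative of $\bF_2^n$ is a power $T^n$ of a fixed simple group, which has many representations of bounded dimension. To our knowledge no logarithmic bound was known there. \\

Our first theorem gives such a bound for all products of non-abelian finite simple groups, with constants independent of the factors.

\begin{theorem}
\label{thm_comb}
Let $\Gamma = \bigoplus_{i \in I} T_i$, where $I$ is finite or countable and every $T_i$ is a non-abelian finite simple group. If $B \subset \Gamma$ has $d^*(B) = \beta > 0$, then there is a set $N \subset I$ with
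\[
|N| \leq 13 \log(1/\beta) \qand \prod_{i \in N} d_{T_i} \leq \beta^{-144}
\]
such that
\[
(BB^{-1})^8 \supset \bigoplus_{i \notin N} T_i = U_{S,\frac{1}{2}}.
\]
Here $S$ consists of one non-trivial irreducible representation of $T_i$ of dimension $d_{T_i}$ for each $i \in N$.
\end{theorem}

\begin{remark}
If the $T_i$ have bounded order, then the subgroup in Theorem \ref{thm_comb} has index $\beta^{-O(1)}$. Both estimates on $N$ are optimal up to the constants. Indeed, let $T_i = \Alt(b)$ with $b \geq 6$, and let $B$ be the subgroup of elements whose first $s$ coordinates fix the point $1$. Then $\beta = b^{-s}$, and $N$ must contain the first $s$ indices. More generally, every Bohr set $U_{S,\eps} \subset B$ has $\prod_{\sigma \in S} \dim \sigma \geq (b-1)^s$.
\end{remark}

In a symmetric group the structure of a large set is described by subgroups that are not normal. Our second theorem finds the largest alternating subgroup one can hope for. It uses an absolute number of factors and holds down to exponentially small densities. We write $[n] = \{1,\ldots,n\}$, and $\Alt(\Omega)$ for the group of even permutations supported in $\Omega$.

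\begin{theorem}
\label{thm_sym}
There are absolute constants $k$, $C$ and $c > 0$ with the following property. If $A \subset \Sym(n)$ has density $\alpha \geq e^{-cn}$, then there is a set $\Omega \subset [n]$ with
\[
|\Omega| \geq \frac{n}{2}, \qquad \binom{n}{|\Omega|} \leq \alpha^{-C} \qand (AA^{-1})^k \supset \Alt(\Omega).
\]
Moreover, for every $A \subset \Sym(n)$ of any density $\alpha > 0$, the set $(AA^{-1})^k$ contains a subgroup of index at most $2\alpha^{-C\log(2 + \log(1/\alpha))}$. If $\alpha \geq \exp(-n^{1-\eps})$ with $0 < \eps < 1$, then the index is at most $2\alpha^{-C/\eps}$.
\end{theorem}

The subgroups $\Sym(t) \times \Sym(n-t)$ show that the bound on $\binom{n}{|\Omega|}$ is optimal up to the value of $C$. \\

We next state a dynamical version of Theorem \ref{thm_comb}, which needs no amenability and allows Lie factors. By a \textbf{simple compact group} we mean a non-abelian finite simple group, or a compact connected simple Lie group with trivial centre.

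\begin{theorem}
\label{thm_erg}
Let $\Gamma$ be a discrete group, let $K$ be a finite or countable product of simple compact groups, and let $\tau : \Gamma \to K$ be a homomorphism with dense image. Let $(Y,\nu)$ be a probability measure preserving $\Gamma$-space such that every finite-dimensional subrepresentation of $L^2(\nu)$ extends continuously to $K$. Let $B \subset Y$ have measure $\beta > 0$, and put
\[
R = \big\{ \gamma \in \Gamma \, : \, \nu(B \cap \gamma B) > 0 \big\}.
\]
Then $R^{14} \supset U_{S,\beta^2/2}$ for some $S$ with
\[
|S| \leq 13 \log(1/\beta) \qand \prod_{\sigma \in S} \dim \sigma \leq \beta^{-288}.
\]
\end{theorem}

All three theorems rest on a statement about arbitrary products. Let $K = \prod_{i \in I} K_i$ be a finite or countable product of non-trivial compact metrizable groups. For $J \subset I$, we regard $K_J = \prod_{i \in J} K_i$ both as a subgroup and as a quotient of $K$. We call a set $E \subset K$ \textbf{$\alpha$-rich} if, for every cofinite $J \subset I$, there are Borel sets $A_1, A_2, A_3 \subset K_J$ with
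\[
m_{K_J}(A_j) \geq \alpha \quad (j = 1,2,3) \qand A_1 A_2 A_3 \subset E.
\]
For example, if $A \subset K$ is a Borel set of measure $\alpha > 0$, then $(AA^{-1})^2$ is $\alpha$-rich. Indeed, Fubini's theorem gives $x \in A$ such that $A' = Ax^{-1} \cap K_J$ has measure at least $\alpha$ in $K_J$, and $A'(A')^{-1}A' \subset (AA^{-1})^2$.

\begin{theorem}
\label{thm_cpt}
Let $K = \prod_{i \in I} K_i$ be as above, let $\alpha > 0$, and let $E \subset K$ be $\alpha$-rich. Then there is a set $N \subset I$ with
\[
|N| \leq 13 \log(1/\alpha) \qand \prod_{i \in N} d_{K_i} \leq \alpha^{-144}
\]
such that every commutator of two elements of $K_{I \setminus N}$ is a commutator of two elements of $E$. In particular, if the $K_i$ are simple compact groups, then
\[
EEE^{-1}E^{-1} \supset K_{I \setminus N},
\]
and $(AA^{-1})^8$ contains such a subgroup for every Borel set $A$ of measure $\alpha$.
\end{theorem}

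\begin{remark}
We do not prove the abelian conjecture, and we do not know whether three or four factors would suffice in Theorem \ref{thm_comb}. Theorem \ref{thm_cpt} does show that, for powers of a fixed finite group $F$, the abelianization is the only remaining difficulty. If every element of $[F,F]$ is a product of $w$ commutators and $A \subset F^n$ has density $\alpha$, then $(AA^{-1})^{8w}$ contains $[F,F]^{[n] \setminus N}$ with $|N| \leq 13\log(1/\alpha)$.
\end{remark}

\subsection{Organization of the paper}

Section \ref{sec:deduce} derives Theorems \ref{thm_comb} and \ref{thm_erg} from Theorem \ref{thm_cpt}. Section \ref{sec:outline} reduces Theorems \ref{thm_cpt} and \ref{thm_sym} to two propositions. Their proofs occupy Sections \ref{sec:prop1} and \ref{sec:prop2}.

\section{Proofs of Theorems \ref{thm_comb} and \ref{thm_erg} assuming Theorem \ref{thm_cpt}}
\label{sec:deduce}

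We first recall an observation from the usual proof of Jordan's theorem. If $T$ is a non-abelian finite simple group and $\sigma$ is a non-trivial unitary representation of $T$, then
\begin{equation}
\label{eq_jordan}
|g|_\sigma \geq \tfrac{1}{2} \quad \textrm{for all $g \neq e$}.
\end{equation}
To see this, choose $g \neq e$ with $|g|_\sigma$ minimal. This number is positive because $\sigma$ is faithful. Every conjugate $g'$ of $g$ satisfies $|[g,g']|_\sigma \leq 2|g|_\sigma^2$. If $|g|_\sigma < 1/2$, then minimality forces $[g,g'] = e$, so the conjugates of $g$ generate a non-trivial abelian normal subgroup. This is impossible.

\subsection{Proof of Theorem \ref{thm_comb}}

The equality in the theorem follows from \eqref{eq_jordan}. If $I$ is finite, the inclusion is a case of Theorem \ref{thm_cpt}.

Otherwise, let $F_1 \subset F_2 \subset \cdots$ be finite sets exhausting $I$, and put $\Gamma_n = \bigoplus_{i \in F_n} T_i$. Averaging the integer $|B \cap \Gamma_n x|$ over $x$ in left F\o lner sets shows that it is at least $\beta|\Gamma_n|$ for some $x$. Apply Theorem \ref{thm_cpt} to $Bx^{-1} \cap \Gamma_n$. We get $N_n \subset F_n$, satisfying the two required bounds, with $\bigoplus_{i \in F_n \setminus N_n} T_i \subset (BB^{-1})^8$.

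Along a subsequence, the indicator functions of $N_n$ converge pointwise to that of a set $N$, which satisfies the same bounds. Every finite subset of $I \setminus N$ lies in some $F_n \setminus N_n$, and the theorem follows.

\subsection{Proof of Theorem \ref{thm_erg}}

Let $\pi$ be the representation of $\Gamma$ on $L^2(\nu)$, and let $\cH_o$ be the closed span of its finite-dimensional subrepresentations. By hypothesis, $\pi|_{\cH_o} = \theta \circ \tau$ for a strongly continuous representation $\theta$ of $K$. Write $\beta^{-1/2}\chi_B = u_o + u_1$ with $u_o \in \cH_o$ and $u_1 \perp \cH_o$. Then
\begin{equation}
\label{eq_split}
\beta^{-1}\nu(B \cap \gamma B) = \psi(\tau(\gamma)) + \langle \pi(\gamma)u_1,u_1 \rangle, \quad \textrm{where $\psi(x) = \langle \theta(x)u_o,u_o \rangle$}.
\end{equation}

We use the invariant mean $\eta$ on the uniform closure of the Fourier--Stieltjes algebra of $\Gamma$. It satisfies $\eta(f \circ \tau) = \int f \, dm_K$ for $f \in C(K)$, and $\eta(|\varphi|^2) = 0$ for every matrix coefficient $\varphi$ of $\cH_o^\perp$; see \cite[Section 4]{BG}. Consequently:

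\smallskip
\noindent $(*)$ \emph{If $O \subset K$ is non-empty and open, $\eps > 0$, and $\varphi_1, \varphi_2$ are matrix coefficients of $\cH_o^\perp$, then some $\delta \in \tau^{-1}(O)$ has $|\varphi_1(\delta)|, |\varphi_2(\delta)| < \eps$.}
\smallskip

\noindent Otherwise, a non-zero continuous $f : K \to [0,1]$ supported in $O$ would satisfy $\eps^2 f \circ \tau \leq |\varphi_1|^2 + |\varphi_2|^2$, and applying $\eta$ would give a contradiction.

By $(*)$, \eqref{eq_split} and continuity, we have $0 \leq \psi \leq 1$. The set $V = \{\psi > 0\}$ is open and symmetric. Suppose that $\tau(\gamma) \in V^2$. For small $\eps > 0$, the open set
\[
O = \big\{ x \in K \, : \, \psi(x) > \eps, \ \psi(x^{-1}\tau(\gamma)) > \eps \big\}
\]
is non-empty. Apply $(*)$ to the coefficients $\langle \pi(\cdot)u_1,u_1 \rangle$ and $\langle \pi(\cdot)u_1,\pi(\gamma)u_1 \rangle$. By \eqref{eq_split}, the resulting $\delta$ has $\delta \in R$ and $\delta^{-1}\gamma \in R$. Hence $\tau^{-1}(V^2) \subset R^2$. Since $\tau$ has dense image, $\tau^{-1}(OO') = \tau^{-1}(O)\tau^{-1}(O')$ for all open sets $O, O'$, and so
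\begin{equation}
\label{eq_pull}
\tau^{-1}(V^{14}) \subset R^{14}.
\end{equation}

For a closed subgroup $L$ of $K$, the integral $\int_L \psi \, dm_L$ is the squared norm of the projection of $u_o$ onto the $L$-fixed vectors. It is therefore at least $|\langle u_o,1 \rangle|^2 = \beta$, and so $m_L(V \cap L) \geq \beta$. Thus $V^3$ is $\beta$-rich. Theorem \ref{thm_cpt} gives a set $N$, with the bounds stated there for $\alpha = \beta$, such that
\begin{equation}
\label{eq_V12}
K_{I \setminus N} \subset V^{12}.
\end{equation}

We treat the coordinates in $N$ by Bogolyubov's argument. Expand
\[
\psi(x) = \sum_{\sigma \in \widehat{K}} (\dim \sigma) \tr\big(P_\sigma \sigma(x)\big),
\]
where $P_\sigma \geq 0$ and $\sum_\sigma (\dim \sigma) \tr P_\sigma = \psi(e) \leq 1$. In particular, $\|P_\sigma\|_{\mathrm{op}} \leq 1/\dim \sigma$. The function $\psi * \psi$ has the same expansion with $P_\sigma^2$ in place of $P_\sigma$. There the trivial representation contributes at least $\beta^2$. The terms with $\dim \sigma > 2\beta^{-2}$ have total modulus at most $\beta^2/2$, and every term with $|x|_\sigma \leq 1$ has non-negative real part. Therefore
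\begin{equation}
\label{eq_V2}
\big\{ x \in K \, : \, |x|_\sigma \leq 1 \ \textrm{ whenever $\dim \sigma \leq 2\beta^{-2}$} \big\} \subset V^2.
\end{equation}

For $i \in N$, let $\sigma_i$ be a non-trivial irreducible representation of $K_i$ of least dimension if $K_i$ is finite, and the complexified adjoint representation otherwise. Since $K_i$ embeds in a unitary group of degree $d_{K_i}$, we have $\dim \sigma_i \leq d_{K_i}^2$. The pull-backs of the $\sigma_i$ to $\Gamma$ thus form a set $S$ with the required bounds.

Let $\gamma \in U_{S,\beta^2/2}$, and write $\tau(\gamma) = x'x$ with $x' \in K_{I \setminus N}$ and $x \in K_N$. By \eqref{eq_jordan}, $x$ lies in the product $L$ of the connected factors of $K_N$. Choose a maximal torus of $L$ containing $x$. Every root $a$ satisfies $|a(x) - 1| < \beta^2/2$.

As $L$ has trivial centre, zero is a weight of each of its irreducible representations. Any two weights of such a representation are joined by a chain of distinct weights whose successive differences are roots. Hence each weight of a representation $\sigma$ of $L$ is a sum of fewer than $\dim \sigma$ roots, and $|x|_\sigma \leq (\dim \sigma)\beta^2/2$. By \eqref{eq_V2} we get $x \in V^2$. Now \eqref{eq_V12} and \eqref{eq_pull} give $\gamma \in R^{14}$.

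\section{An outline of the proofs of Theorems \ref{thm_cpt} and \ref{thm_sym}}
\label{sec:outline}

Both proofs have two stages. We first show that a short product takes all possible values on a fixed set of coordinates, with no control over the remaining ones. We then use commutators or conjugation to cancel the uncontrolled part exactly. No convolution on the whole group is shown to be almost periodic, so the obstruction in \cite{HKL} does not arise. The use of commutators to cut down supports goes back to Bochert's work on permutation groups; see \cite[Section 3.3]{DM}.

The first stage is provided by the following two propositions. Let $\phi = (1+\sqrt{5})/2$, and attach to each factor $K_i$ the weight
\[
w_i = \max\Big( \phi, \, \tfrac{1}{25} d_{K_i}^{1/3} \Big).
\]

\begin{proposition}
\label{prop_triple}
Let $K = \prod_{i \in I} K_i$ be as in Theorem \ref{thm_cpt}, and let $A_1, A_2, A_3 \subset K$ be Borel sets of positive measures $\alpha_1, \alpha_2, \alpha_3$. Then there is a finite set $N \subset I$ with
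\[
\prod_{i \in N} w_i \leq \frac{1}{\alpha_1 \alpha_2 \alpha_3}
\]
such that $A_1A_2A_3$ projects onto $K_{I \setminus N}$.
\end{proposition}

\begin{proposition}
\label{prop_perm}
Let $n \geq 20$, and let $A \subset \Sym(n)$ have density at least $e^{-n/100}$. Then there is a set $X \subset [n]$ with $|X| \geq n/200$ such that every permutation of $X$ is the restriction to $X$ of an element of $AA^{-1}$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm_cpt} assuming Proposition \ref{prop_triple}}

Since $E$ is $\alpha$-rich, Proposition \ref{prop_triple} gives a set $N_1$ with $\prod_{i \in N_1} w_i \leq \alpha^{-3}$ such that $E$ projects onto $K_{I \setminus N_1}$. Apply the proposition a second time, inside the \emph{subgroup} $K_{I \setminus N_1}$. We get $N_2 \subset I \setminus N_1$ with $\prod_{i \in N_2} w_i \leq \alpha^{-3}$ such that $E \cap K_{I \setminus N_1}$ projects onto $K_{I \setminus N}$, where $N = N_1 \cup N_2$.

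Let $g, h \in K_{I \setminus N}$. By the choice of $N_1$ there is $x \in E$, and by the choice of $N_2$ there is $y \in E$, with the following coordinates, where $*$ stands for an uncontrolled entry:
\[
\begin{array}{c|ccc}
 & N_1 & N_2 & I \setminus N \\ \hline
x & * & e & g \\
y & e & * & h
\end{array}
\]
It follows that $[x,y] = [g,h]$.

We have $\prod_{i \in N} w_i \leq \alpha^{-6}$. Since $w_i \geq \phi$ and $6/\log \phi < 13$, this gives $|N| \leq 13 \log(1/\alpha)$. Since $\phi^7 > 25$, we also have
\[
w_i^8 \geq \tfrac{1}{25}\phi^7 d_{K_i}^{1/3} \geq d_{K_i}^{1/3},
\]
and hence $\prod_{i \in N} d_{K_i} \leq \alpha^{-144}$.

Finally, every element of a simple compact group is a commutator. For finite groups this is the Ore conjecture, proved by Liebeck, O'Brien, Shalev and Tiep \cite{LOST}. For Lie groups it is a theorem of Got\^o \cite{Goto}. The property passes to direct products, which proves the last assertion.

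\subsection{Proof of Theorem \ref{thm_sym} assuming Propositions \ref{prop_triple} and \ref{prop_perm}}

Put $D = AA^{-1}$ and $\ell = \log(1/\alpha)$, and suppose first that $\ell \leq cn$. By taking $c$ small we may assume that $n$ is large, since otherwise $\alpha > 1/2$ and $D = \Sym(n)$. Averaging over right cosets shows that every subgroup $L$ has a subset $A'$ with
\begin{equation}
\label{eq_coset}
|A'| \geq \alpha|L| \qand A'(A')^{-1} \subset D.
\end{equation}

Let $X$ be given by Proposition \ref{prop_perm}. If $y \in D$ restricts to $h \in \Alt(X)$, then $ygy^{-1} = hgh^{-1}$ for all $g \in \Alt(X)$. Hence $D^3$ contains the union $Q$ of all $\Alt(X)$-conjugates of $D \cap \Alt(X)$. By \eqref{eq_coset}, for large $n$,
\[
|Q| \geq \alpha |\Alt(X)| \geq |\Alt(X)|^{1/2}.
\]
Liebeck and Shalev \cite[Theorem 1.1]{LS} proved that there is an absolute constant $C_0$ such that a conjugation-invariant subset $Q$ of a non-abelian finite simple group $T$, with $|Q| > 1$, satisfies $Q^j = T$ whenever $j \geq C_0 \log|T|/\log|Q|$. Thus
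\begin{equation}
\label{eq_seed}
\Alt(X) \subset D^{k_0} \qand |X| \geq n/200,
\end{equation}
with $k_0$ absolute. We now enlarge $X$ by means of Theorem \ref{thm_cpt}.

\begin{lemma}
\label{lem_grow}
Suppose that $\Alt(X) \subset D^j$. Let $F \subset [n] \setminus X$, and let $b \geq 5$ be an integer with $b|F| \leq |X|$. Then there is $F' \subset F$ with
\[
b^{|F \setminus F'|} \leq \alpha^{-144} \qand \Alt(X \cup F') \subset D^{3j+16}.
\]
\end{lemma}

\begin{proof}
Choose disjoint blocks $B_p$, for $p \in F$, where $B_p$ consists of $p$ and $b$ points of $X$. As $b \geq 5$, we have $d_{\Alt(B_p)} = b$. Apply \eqref{eq_coset} and Theorem \ref{thm_cpt} in the subgroup $\prod_{p \in F} \Alt(B_p)$. We obtain $F' \subset F$, with the stated bound, such that $\prod_{p \in F'} \Alt(B_p) \subset D^8$. We may assume that $F'$ is non-empty.

Let $h \in D^8$ be a product of $3$-cycles, one in each $B_p$ with $p \in F'$, and each moving $p$. Put $X' = h(X)$. Then
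\[
\Alt(X') \subset D^{j+16}, \qquad X' \setminus X = F' \qand |X \cap X'| = |X| - |F'| \geq 4|F'|.
\]
The groups $\Alt(X)$ and $\Alt(X')$ are $|F'|$-transitive, since $|F'| \leq |X| - 2$.

Let $g \in \Alt(X \cup F')$. Choose $u \in \Alt(X)$ carrying $g(F') \cap X$ into $X \cap X'$, so that $ug(F') \subset X'$. Then choose $v \in \Alt(X')$ such that $vug$ fixes $F'$ pointwise. We have $vug \in \Alt(X)$, and therefore $g \in \Alt(X)\Alt(X')\Alt(X) \subset D^{3j+16}$.
\end{proof}

Start from \eqref{eq_seed}, and split $[n] \setminus X$ into at most $2000$ sets of size at most $n/1000$. Apply Lemma \ref{lem_grow} with $b = 5$ to each of them in turn. We get $\Alt(X_1) \subset D^{k_1}$, where $s = n - |X_1| \leq C_1 \ell$ and $k_1, C_1$ are absolute. If $c$ is small enough, then $s \leq n/100$.

If $s = 0$, take $\Omega = [n]$. Otherwise, apply the lemma once more with
\[
F = [n] \setminus X_1 \qand b = \Big\lfloor \frac{n-s}{s} \Big\rfloor \geq \frac{n}{2s}.
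\]
We obtain $\Alt(\Omega) \subset D^{k}$ with $k = 3k_1 + 16$, where $t = n - |\Omega|$ satisfies $t \leq s$ and $(n/2s)^t \leq \alpha^{-144}$. If $t > 0$, then
\[
\binom{n}{t} \leq \Big(\frac{n}{2s}\Big)^t \Big(\frac{2es}{t}\Big)^t \leq \alpha^{-144} e^{2s} \leq \alpha^{-144-2C_1}.
\]
This proves the first assertion.

The index of $\Alt(\Omega)$ is at most $2n^t$, and we may again assume $t > 0$. We have $t \leq C_1\ell$ and $t\log(n/t) = O(\ell)$, so $t \log n = O(\ell \log(2+\ell))$. If $\ell \leq n^{1-\eps}$, then $\eps \log n \leq \log(n/t) + \log C_1$, so $t \log n = O(\ell/\eps)$.

It remains to consider $\ell > cn$, where we use the trivial subgroup. Here $\log n! \leq (\ell/c)\log n$ and $\log n = O(\log(2+\ell))$. If also $\ell \leq n^{1-\eps}$, then $\log n \leq \eps^{-1}\log(1/c)$. Both index bounds follow after enlarging $C$.

\section{Proof of Proposition \ref{prop_triple}}
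\label{sec:prop1}

We induct on the number of factors, slicing the sets according to the measures of their fibres. This is the familiar scheme from proofs of the Brunn--Minkowski inequality and from compression arguments for sumsets, such as \cite{GT}. The golden ratio appears much as it does in Frankl's bounds for $3$-wise intersecting families \cite{Fra}.

Let $H$ be a non-trivial compact group, and put $d = d_H$ and $w = \max(\phi, d^{1/3}/25)$. Call $(t_1,t_2,t_3) \in [0,1]^3$ \textbf{admissible} if two of its entries have sum at least $1$, or if $t_1t_2t_3 \geq 1/d$. For an admissible triple and Borel sets $X_1, X_2, X_3 \subset H$,
\begin{equation}
\label{eq_cover}
m_H(X_j) > t_j \ \textrm{ for $j = 1,2,3$} \quad \Longrightarrow \quad X_1X_2X_3 = H.
\end{equation}
In the first case this is the pigeonhole principle, after fixing an element of the remaining set. In the second case it is Gowers's lemma \cite{Gow}: with $\mu = \prod_j m_H(X_j) > 1/d$, Plancherel's theorem gives
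\[
\big\|\chi_{X_1} * \chi_{X_2} * \chi_{X_3} - \mu\big\|_\infty \leq (\mu/d)^{1/2} < \mu.
\]

\begin{lemma}
\label{lem_onedim}
Let $f_1, f_2, f_3 : [0,1] \to [0,\infty)$ be non-increasing functions with integral $1$. Then either $f_1(0)f_2(0)f_3(0) \geq w$, or there is an admissible triple with $f_1(t_1)f_2(t_2)f_3(t_3) \geq 1$.
\end{lemma}

\begin{proof}
Each $f_j(0)$ is at least $1$. By symmetry we may assume that the largest of them is $M = f_3(0)$. If $M \geq w$ we are in the first alternative, so suppose that $M < w$.

Assume first that $M \leq \phi$. Integrating $(M - f_1(t))(M - f_2(1-t)) \geq 0$ gives
\[
\int_0^1 f_1(t)f_2(1-t) \, dt \geq 2M - M^2.
\]
Hence, for some $t$, the admissible triple $(t,1-t,0)$ gives a product of at least
\[
M^2(2-M) = 1 + (M-1)(1 + M - M^2) \geq 1.
\]

Assume now that $\phi < M < w$. Put $s = d^{-1/3}$, so that $sM < 1/25$. From $1 \leq sM + f_j(s)$ we get $f_j(s) \geq 24/25$ for each $j$. The triple $(s,s,s)$ is admissible, so we may assume that $f_1(s)f_2(s)f_3(s) < 1$. Then $f_j(s) \leq (25/24)^2 < 1.09$ for each $j$. Splitting the integral of $f_j$ at $s$ and $1/2$ gives
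\[
1 \leq sM + \tfrac{1}{2}f_j(s) + \tfrac{1}{2}f_j(\tfrac{1}{2}),
\]
and so $f_j(1/2) \geq 0.83$. The admissible triple $(\frac12,\frac12,0)$ now gives a product of at least $0.83^2 \phi > 1$.
\end{proof}

Suppose that $I$ is finite. The proposition is trivial for $I = \emptyset$. Otherwise fix $i \in I$ and write $K = K' \times H$ with $H = K_i$. For $j = 1,2,3$ and $t \in [0,1]$, let $A_j(t)$ be the Borel set of points in $K'$ above which the fibre of $A_j$ has $m_H$-measure greater than $t$. By Fubini's theorem, the functions
\[
f_j(t) = \alpha_j^{-1} m_{K'}(A_j(t))
\]
satisfy the hypotheses of Lemma \ref{lem_onedim}.

In the first alternative of the lemma, apply the induction hypothesis to the sets $A_j(0)$. Their measures have product at least $w_i\alpha_1\alpha_2\alpha_3$. We obtain $N' \subset I \setminus \{i\}$ with
\[
w_i \prod_{i' \in N'} w_{i'} \leq \frac{1}{\alpha_1\alpha_2\alpha_3}.
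\]
Every point of $A_j(0)$ lifts to $A_j$, so $N = N' \cup \{i\}$ has the required property.

In the second alternative, apply the induction hypothesis to the sets $A_j(t_j)$, whose measures have product at least $\alpha_1\alpha_2\alpha_3$. Let $N \subset I \setminus \{i\}$ be the resulting set. Given $z \in K_{I \setminus N}$, there are $x_j \in A_j(t_j)$ such that $x_1x_2x_3$ agrees with $z$ outside $N \cup \{i\}$. By \eqref{eq_cover}, the product of the fibres above $x_1, x_2, x_3$ is all of $H$. So the $i$-th coordinate of $z$ can be matched too. This completes the induction. \\

Now let $I$ be infinite. The possible values of $\prod_{i \in N} w_i$ have no finite accumulation point. By inner regularity, it therefore suffices to treat compact sets $A_j$. Let $F_1 \subset F_2 \subset \cdots$ be finite sets exhausting $I$. The finite case, applied to the projections of the $A_j$ to $K_{F_n}$, gives sets $N_n \subset F_n$.

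Pass to a subsequence along which their indicator functions converge pointwise to that of a set $N$. This set obeys the same weight bound, and in particular it is finite. Every finite subset of $I \setminus N$ lies in some $F_n \setminus N_n$, so the projection of $A_1A_2A_3$ to $K_{I \setminus N}$ is dense. It is also compact, and hence equal to $K_{I \setminus N}$.

\section{Proof of Proposition \ref{prop_perm}}
\label{sec:prop2}

A \textbf{line} in $[n]^X$ is obtained by fixing all coordinates but one. Call a non-empty set $Z \subset [n]^X$ \textbf{thick} if every line that meets $Z$ contains more than $n/2$ of its points. Sets of this kind appear in work of Raz and McKenzie \cite{RM}. They are variants of the pseudo-cubes of Daniely and Shalev-Shwartz \cite{DS}.

Any two thick subsets of $[n]^X$ intersect. Indeed, their projections along one coordinate are thick, so by induction they have a common point. Each of the two sets contains more than half of the line above that point.

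We find thick sets with a Sauer--Shelah type lemma. A bound of this form for pseudo-cubes is due to Hanneke, Meng, Moran and Shaeiri \cite{HMMS}. We include the proof of the case we need.

\begin{lemma}
\label{lem_sauer}
Let $n \geq 2$ and $Y \subset [n]^r$ with $|Y| > e^{-0.32 r} n^r$. Then there is $X \subset [r]$ with $|X| > r/10$ such that the projection $Y_X \subset [n]^X$ contains a thick set.
\end{lemma}

\begin{proof}
Suppose not, and put $q = \lfloor n/2 \rfloor$. The monomials $y_1^{e_1} \cdots y_r^{e_r}$ with $0 \leq e_j < n$ span the real functions on $[n]^r$. Call $j$ \emph{heavy} in such a monomial if $e_j \geq q$.

Let $|X| > r/10$. We claim that the functions on $Y_X$ are spanned by those monomials in $(y_j)_{j \in X}$ in which some $j \in X$ is not heavy. Otherwise there is a non-zero function $G$ on $[n]^X$, supported in $Y_X$, that is orthogonal to all of them. The restriction of $G$ to any line is then orthogonal to the polynomials of degree less than $q$. By Lagrange interpolation, this restriction either vanishes or is non-zero at $q+1 > n/2$ points or more. So the support of $G$ is thick, contrary to our assumption.

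It follows that a monomial whose set of heavy indices is $X$ agrees on $Y$ with a linear combination of monomials having fewer heavy indices. By repeating this, we see that the functions on $Y$ are spanned by monomials with at most $r/10$ heavy indices. In a random monomial, the indices are heavy independently with probability at least $1/2$. Hoeffding's inequality therefore gives
\[
|Y| \leq e^{-2(2/5)^2 r} n^r = e^{-0.32 r} n^r,
\]
a contradiction.
\end{proof}

To prove the proposition, let $r = \lfloor n/10 \rfloor \geq n/20$ and
\[
Y = \big\{ (a^{-1}(1),\ldots,a^{-1}(r)) \, : \, a \in A \big\} \subset [n]^r.
\]
Each tuple comes from at most $(n-r)!$ permutations. Since $\log(10/9) < 0.11$,
\[
|Y| \geq e^{-n/100} \frac{n!}{(n-r)!} \geq e^{-r/5} \Big(\frac{9n}{10}\Big)^r > e^{-0.32r} n^r.
\]
Lemma \ref{lem_sauer} gives a set $X$ with $|X| \geq n/200$ and a thick set $Z \subset Y_X$.

Let $h$ be a permutation of $X$. The set $\{ z \circ h : z \in Z \}$ is thick as well, so it meets $Z$. Hence there are $a, b \in A$ with $a^{-1}(h(x)) = b^{-1}(x)$ for all $x \in X$. In other words, $ab^{-1} \in AA^{-1}$ restricts to $h$ on $X$.

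\end{document}
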